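\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\del}{\partial}

\begin{document}

\begin{center}
{\large\bf Multi-Centre and Hairy Supersymmetric AdS$_5$ Black Holes\\
with Independent Rotation Parameters}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that $SO(6)$ gauged five-dimensional supergravity has supersymmetric, asymptotically globally AdS solutions containing any number of black holes. Each horizon has the near-horizon geometry of a small Kunduri--Lucietti--Reall black hole, with its own three charges and two unequal rotations. The positions of the centres are arbitrary. The exterior is smooth and has no closed timelike curves, and the curvature scalars stay bounded at the horizons. The fields continue through each horizon as a H\"older continuous weak solution. We also obtain a second class of solutions, in which the black holes carry fully back-reacted charged scalar hair specified by three holomorphic functions.
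\end{abstract}

\section{Introduction}

Superposing supersymmetric black holes is much harder in gauged supergravity than in the ungauged theory. Without gauging, one adds harmonic functions on a fixed base space. With gauging, the base is itself an unknown, and is subject to a non-linear equation of high order \cite{gg,cm}.

The first supersymmetric AdS$_5$ black holes had equal angular momenta \cite{gr}. Chong, Cveti\v c, L\"u and Pope \cite{cclp} found non-extremal solutions with independent rotation parameters, and extracted from them a two-parameter family of regular BPS black holes. Further examples followed \cite{cclp2}. Wu \cite{wu} later obtained the non-extremal solution with all six conserved charges independent. The largest known BPS family is the four-parameter solution of Kunduri, Lucietti and Reall (KLR) \cite{klr}. There are uniqueness theorems for it, which assume a smooth or analytic horizon, together with $SU(2)$ symmetry or with toric symmetry and further structure \cite{unique}.

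All these solutions have one horizon and no hair. The multi-centre metrics of \cite{ls} are complex, and other evidence for bound states in AdS comes from probes \cite{probe}. Hairy BPS black holes were conjectured in \cite{bmp}. Numerical evidence was reported in \cite{ms}, but it was later found that the scalar destroys the horizon of those solutions in the BPS limit \cite{dms}. Probe scalar modes with enough angular momentum do decay at the horizon \cite{choi}.

Here we show that any number of sufficiently small KLR black holes, each with independent rotation parameters, can be placed at arbitrary points of global AdS$_5$. We then show that they can be dressed with an infinite-dimensional family of charged scalar condensates. As far as we know, these are the first existence results for either kind of solution. They are exact solutions of the non-linear equations, obtained by a convergent iteration.

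The charges have to be small, and we do not enlarge the non-extremal family. We also do not claim that the horizons are smooth. For any prescribed $\gamma<1$, the fields extend through them with H\"older exponent $\gamma$ and square-integrable first derivatives, and the field equations hold there with no distributional source. Some loss of smoothness is to be expected. It occurs for multi-centre black holes in the ungauged theory \cite{cr}, and generically for extremal black holes in AdS \cite{hks}.

Our strategy is a familiar one in geometric analysis. We perturb a hyperbolic background in weighted spaces \cite{gl}, and add finitely many parameters at each puncture \cite{mpu}. It succeeds because the linearised BPS equations can be made triangular, with a boundary condition that leaves the conformal boundary undeformed.

\section{Multi-Centre Black Holes with Unequal Rotations}

We work first in the $U(1)^3$ truncation used in \cite{cclp}. With $g=1$ and $X_1X_2X_3=1$, its Lagrangian is
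\begin{equation}
e^{-1}\mathcal L=R-\sum_i\Big[\frac{(\del X_i)^2}{2X_i^2}+\frac{(F^i)^2}{4X_i^2}-\frac4{X_i}\Big]
+\tfrac14\epsilon^{\mu\nu\rho\sigma\lambda}F^1_{\mu\nu}F^2_{\rho\sigma}A^3_\lambda\,.\label{lag}
\end{equation}
Let $h$ be a four-dimensional K\"ahler metric, with K\"ahler form $J$, Ricci form $\cR$ and volume form $\vol=\frac12J^2$. We write $d^c=i(\bar\del-\del)$ and $\Lambda\alpha=\alpha\wedge J/\vol$, so that the Laplacian is $\Delta=\Lambda dd^c$. The traceless $(1,1)$ part of a 2-form, which is its anti-self-dual part in this orientation, is denoted by $\alpha^-$. The indices $(i,j,k)$ are always a permutation of $(1,2,3)$.

Consider the fields
\begin{gather}
ds^2=-f^2(dt+\omega)^2+f^{-1}h\,,\qquad f^{-3}=H_1H_2H_3\,,\nonumber\\
X_i=\frac1{fH_i}\,,\qquad A^i=\beta^i-\frac{dt+\omega}{H_i}\,,\qquad \beta^i=d^cu_i\,,\label{fields}
\end{gather}
with $H_i>0$. By \cite{gr}, they are supersymmetric and solve all the field equations provided that
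\begin{subequations}\label{bps}
\begin{align}
\cR+\textstyle\sum_id\beta^i&=0\,,\label{e1}\\
\Lambda d\beta^i-2(H_j+H_k)&=0\,,\label{e2}\\
\big(d\omega-\tfrac12\textstyle\sum_iH_i\,d\beta^i\big)^-&=0\,,\label{e3}\\
\Delta H_i+d\beta^j\wedge d\beta^k/\vol-2\Lambda d\omega&=0\,.\label{e4}
\end{align}
\end{subequations}
This form of the equations is taken from section 3 of \cite{llpv}, where the base has the opposite orientation.

For global AdS$_5$, the base is the unit ball $B\subset\mathbb C^2$ with its complex hyperbolic metric $h_0$, and
\begin{equation}
y=1-|z|^2,\quad J_0=-\tfrac14dd^c\log y,\quad H_i=1,\quad \beta^i=\omega_0=-\tfrac12d^c\log y\,.
\end{equation}

We begin by putting the known black holes in a convenient form. We then state the multi-centre result and reduce it to a linear problem, solve that problem, and study the global structure.

\subsection{The single-centre black holes}\label{single}

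Take four small parameters $q_1,q_2,q_3,b$, and define
\begin{gather}
c=1-\textstyle\sum_iq_i\,,\qquad E=q_1q_2+q_2q_3+q_3q_1+b^2,\qquad D=q_1q_2q_3-\tfrac14E^2-cb^2,\nonumber\\
L_i=q_i-b\xi\,,\qquad P=(1-\xi^2)(c+b\xi)\,,\qquad W=\tfrac14(E-2b\xi)\,,\\
\sigma=d\psi+\xi\,d\phi\,,\qquad \Omega=d\sigma\,,\qquad \varpi=W\sigma-\tfrac12bP\,d\phi\,.\nonumber
\end{gather}
Here $-1\le\xi\le1$, $\psi+\phi=2\phi_1/(c-b)$ and $\psi-\phi=2\phi_2/(c+b)$. The angles $\phi_1,\phi_2$ have period $2\pi$, and $(\xi,\phi_1,\phi_2)$ are coordinates on $S^3$. For a real constant $\lambda$, put $G=x(1+\lambda x)$ and
\begin{align}
h&=\frac{dx^2}{4G}+\frac G4\sigma^2+\frac x4\Big(\frac{d\xi^2}P+Pd\phi^2\Big),\qquad J=\tfrac14d(x\sigma)\,,\nonumber\\
H_i&=\lambda+\frac{L_i}x\,,\qquad \beta^i=\tfrac12(\lambda x+q_j+q_k)\sigma+\tfrac12b(1-\xi^2)d\phi\,,\label{klr}\\
\omega&=\frac\varpi x+\frac\lambda2\big[(\lambda x+1-c-b\xi)\sigma+b(1-\xi^2)d\phi\big].\nonumber
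\end{align}
Using $d^cx=G\sigma$, $d^c\xi=Pd\phi$ and $\cR=-\frac12dd^c\log(xGP)$, one finds
\begin{gather*}
\cR=-6\lambda J-\textstyle\sum_iL_i\,\Omega\,,\qquad d\beta^i=2\lambda J+\tfrac12(L_j+L_k)\Omega\,,\\
\Delta H_i=-\frac{4\lambda L_i}x-\frac{4bP'}{x^2}\,,\qquad
(d\omega)^{1,1}=\Big(2\lambda^2-\frac{4W}{x^2}\Big)J+\Big(\frac{4W-bP'}{2x}+\frac\lambda2\sum_iL_i\Big)\Omega\,.
\end{gather*}
Since $\Lambda\Omega=4/x$ and $4W-bP'=L_1L_2+L_2L_3+L_3L_1$, equations (\ref{bps}) hold.

For $\lambda=1$ this is the KLR black hole. The constants $A^2,B^2$ of \cite{klr} are $c\mp b$, and their $\mu_i$ are given by $q_i+c=\sqrt{c^2-b^2}\,(1+\mu_i)$. The two angular momenta are unequal when $b\neq0$. Other non-zero values of $\lambda$ amount to rescaling $x$ and $t$. The case $\lambda=0$ is the near-horizon geometry, which we call the \emph{throat}.

To describe the horizon, suppose that $q_i>0$ and $D>0$. With respect to the metric $\sigma^2+d\xi^2/P+Pd\phi^2$ on $S^3$,
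\begin{equation}
\varpi^\sharp=\tfrac14E\,\del_\psi-\tfrac12b\,\del_\phi\,,\qquad \Gamma^3\equiv L_1L_2L_3=D+4|\varpi|^2.\label{gam}
\end{equation}
In particular the $L_i$ are positive. A surface of constant $t$ and $x$ has area $2\pi^2\sqrt{\mathcal A}/(c^2-b^2)$, averaged over $\xi$, where
\begin{gather}
\mathcal A\equiv x^2G\,(H_1H_2H_3-|\omega|_h^2)=D+\lambda D_1x+O(x^2)\,,\nonumber\\
D_1=q_1q_2q_3+cE+(1-c)b^2>0\,.\label{area}
\end{gather}
Up to the regular factor $4f/x$, the inverse metric is
\[
-\frac{\mathcal A}{4xG}\del_t^2-\frac2x\big(\varpi^\sharp+O(x)\big)\del_t+xG\,\del_x^2+(\text{regular angular terms})\,.
\]
It becomes analytic and non-degenerate at $x=0$ if we use
\begin{equation}
v=t-\frac{\sqrt D}{2x}+\frac{\lambda(D_1-2D)}{4\sqrt D}\log x\,,\label{vdef}
\end{equation}
together with angles $\theta$ obtained by translating along $\varpi^\sharp$ by $(2/\sqrt D)\log x$. The $dx/x$ term of $A^i$ is then proportional to $\frac14L_jL_k-\beta^i(\varpi^\sharp)|_{x=0}$. This is a constant, so the term is pure gauge.

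For the throat, $r=\Gamma x/(2\sqrt D)$ satisfies $\nabla v=\del_r$. The metric therefore has the Gaussian null form
\begin{equation}
ds^2=2dv\big(dr+r\,\mathsf k+\tfrac12r^2\mathsf F\,dv\big)+\mathsf g\,,\label{gnc}
\end{equation}
with a function $\mathsf F$, a 1-form $\mathsf k$ and a metric $\mathsf g$ on $S^3$. We shall use later that $d\Gamma+\Gamma\mathsf k=-2\sqrt D\,\varpi/\Gamma^2$ is divergence-free.

\subsection{The multi-centre black holes}\label{multi}

Our main result is the following.

\medskip
{\it Fix distinct points $p_1,\dots,p_N\in B$, and numbers $\frac12<\gamma<1$ and $\delta>0$. For all sufficiently small $\varepsilon>0$, assign to each point any parameters $(q_i,b)$ with
\begin{equation}
0<q_i\le\varepsilon\,,\qquad D\ge\delta\varepsilon^3.\label{range}
\end{equation}
Then (\ref{lag}) has a supersymmetric solution whose base is biholomorphic to $M=B\setminus\{p_1,\dots,p_N\}$, with these properties.
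\begin{enumerate}
\item[(i)] It is smooth on $\mathbb R\times M$ and has no closed causal curves.
\item[(ii)] At large AdS radius $R$, the metric differs from global AdS$_5$ by $O(R^{-\gamma})$ in a static orthonormal frame. The conformal boundary is the round $\mathbb R\times S^3$, the boundary gauge fields are flat, and $X_i=1+O(R^{-2})$.
\item[(iii)] Each point gives a degenerate Killing horizon, whose near-horizon geometry is exactly the throat with the assigned parameters. Scalar polynomials in the curvature and field strengths are bounded there. The fields extend through it as a weak solution of class $C^{0,\gamma}$, with locally square-integrable first derivatives.
\end{enumerate}}

Near each centre, let $w=(w_1,w_2)$ be an automorphism of $B$ that sends the centre to $0$. Put $x=|w|^2$, $\xi=(|w_1|^2-|w_2|^2)/x$ and $\phi_{1,2}=\arg w_{1,2}$, so that $J_0=-\frac14dd^c\log(1-x)$. The throat is now a set of fields on a punctured neighbourhood of the centre. Its complex structure has holomorphic coordinates
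\begin{equation}
Z_1=\frac{x^{(c-b-1)/2}\,w_1}{\sqrt{c+b\xi}}\,,\qquad Z_2=\frac{x^{(c+b-1)/2}\,w_2}{\sqrt{c+b\xi}}\,,
\end{equation}
since $d^c\log|Z_{1,2}|=d\phi_{1,2}$.

Choose $x_0$ so that the balls $x\le5x_0$ are disjoint. Let $\chi(x)$ be a cut-off equal to $1$ for $x\le x_0$ and to $0$ for $x\ge2x_0$. At each centre, introduce a small holomorphic polynomial map $T$ of $\mathbb C^2$, of degree at most two, with $T(0)=0$. Define
\[
\Phi(w)=w+\chi\,[Z+T(Z)-w]
\]
near the centres, and let $\Phi$ be the identity elsewhere. For small parameters this is a diffeomorphism of $M$. We give $M$ the pulled-back complex structure, to which $d^c$ now refers. It is that of the throat for $x\le x_0$, and is standard outside the balls $x<2x_0$.

Let $\hat J$ equal $-\frac14dd^c\log(1-x)$ on the balls $x<5x_0$, and $J_0$ elsewhere. Define $\hat u$ by $\frac12\hat J^2=e^{6\hat u}\,\Phi^*d^4z$. We seek a solution of the form
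\begin{align}
J&=\hat J+dd^c\kappa+\alpha\,,\nonumber\\
u_i&=\hat u+\textstyle\sum\chi\,\big[\tfrac12(\bar q-q_i)\log x+\ell_i(Z)\big]+U_i\,,\label{ansatz}\\
H_i&=1+\textstyle\sum\chi L_i/x+\eta_i\,,\qquad \omega=\omega_0+\sum\chi\,\varpi/x+\nu\,.\nonumber
\end{align}
The sums run over the centres, and $\bar q=\frac13(q_1+q_2+q_3)$. The $\ell_i$ are real affine functions with $\ell_1+\ell_2+\ell_3=0$. The function $\kappa$ is supported in the balls $x\le4x_0$, and $\alpha$ is a closed real $(1,1)$-form that vanishes on the balls $x\le2x_0$. Equation (\ref{e1}) is then implied by
\begin{equation}
\log(J^2/\hat J^2)-2\textstyle\sum_iU_i=0\,.\label{ma}
\end{equation}

Next we specify the function spaces. Let $\rho$ be the smaller of $1$ and the $h_0$-distance to the nearest centre. For a weight $\mathsf w$, let $\cC^m(\mathsf w)$ consist of the tensors whose orthonormal components have $C^{m,1/2}$ norm $O(\mathsf w)$ on each ball of radius $\rho/2$, rescaled to unit size. Fix $n=10$ and $s=1+\gamma/2$, and write $\eta=\sum_i\eta_i$. We require
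\begin{gather}
\kappa\in\cC^{n+2}(\rho^{2\gamma+2}),\qquad \alpha\in\cC^n(y),\qquad U_i\in\cC^{n+2}(\rho^{2\gamma}y),\nonumber\\
\eta_i\in\cC^{n+2}(\rho^{2\gamma-2}y),\qquad \nu\in\cC^{n+1}(\rho^{2\gamma-3}y)\,.\label{spaces}
\end{gather}
On a fixed neighbourhood of infinity we also require
\begin{align}
y\,d(\eta_i/y)&\in\cC^{n+1}(y^s), & \alpha-\tfrac18dd^c\eta&\in\cC^n(y^s),\nonumber\\
U_i-\tfrac12\eta_i+\tfrac14\eta&\in\cC^{n+2}(y^s), & \nu+\tfrac14d^c\eta&\in\cC^{n+1}(y^s).\label{bc}
\end{align}
With the sum of all these norms, the unknowns $\mathcal U=(T,\ell_i,\kappa,\alpha,U_i,\eta_i,\nu)$ form a Banach space.

Let $\mathcal F(\mathcal U;q,b)$ be the collection of left-hand sides of (\ref{ma}) and (\ref{e2})--(\ref{e4}). We project (\ref{e3}) orthogonally onto the anti-self-dual forms of $h_0$. This loses no information, because $h$ is uniformly close to $h_0$. The AdS solution gives $\mathcal F(0;0)=0$. We claim that, near the origin, $\mathcal F$ is a smooth map into
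\begin{equation}
\cC^n(\rho^{2\gamma}y^s)\oplus\cC^n(\rho^{2\gamma-2}y^s)^3\oplus\cC^n(\rho^{2\gamma-4}y^s)\oplus\cC^n(\rho^{2\gamma-4}y^s)^3.\label{target}
\end{equation}

On compact subsets of $M$ this is clear. On an annulus $x\sim x_1\ll1$, rescale $w$ by $x_1^{-1/2}$ and replace $(J,H_i,\omega)$ by $(J/x_1,x_1H_i,x_1\omega)$. This preserves both the equations and the throat. The rescaled $J,d\beta^i,H_i,\omega$ differ from those of the throat by $O(x_1^\gamma)$, with smooth dependence on $\mathcal U$ and the parameters, uniformly in $x_1$. The throat is an exact solution for all $(q_i,b)$, so the rescaled residuals and their variations are also $O(x_1^\gamma)$. This gives the powers of $\rho$ in (\ref{target}). Near infinity all perturbations are $O(y)$, so the non-linear terms are $O(y^2)$. We check below that the linear terms are $O(y^s)$.

We shall also show below that $\del\mathcal F/\del\mathcal U$ is onto at the origin. The surjective implicit function theorem \cite{graves} then says that $\mathcal F=0$ has a solution for all small parameters, with norm bounded by a constant times their size. Since (\ref{range}) implies $b^2\le2\varepsilon^3$, we obtain a solution of (\ref{bps}) with
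\begin{equation}
\|\mathcal U\|\le C\varepsilon\,.\label{bound}
\end{equation}
Here and below, $C$ denotes constants independent of $\varepsilon$.

\subsection{The linearised equations}\label{linear}

All operators in this subsection refer to $h_0$. The equations are covariant, so we may push the fields forward by $\Phi$ and keep the complex structure fixed. To first order in $\mathcal U$, at $q_i=b=0$, the variations are then
\begin{gather}
\dot J=dd^c(\kappa+\kappa_T)+\alpha\,,\qquad \dot u_i=\tfrac16\Delta\kappa_T+\textstyle\sum\chi\ell_i+U_i\,,\qquad \dot H_i=\eta_i\,,\nonumber\\
\kappa_T=-\sum\frac{\chi\,{\rm Re}(\bar w\cdot T(w))}{2(1-x)}\,,\label{var}
\end{gather}
while $\dot\omega-\nu$ is a smooth, compactly supported form on $B$ determined by $T$. With sources $(S_1,S_{2i},S_3,S_{4i})$ in (\ref{target}), the linearised equations read
\begin{subequations}\label{lin}
\begin{align}
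\Lambda\dot J-2\textstyle\sum_i\dot u_i&=S_1\,,\label{l1}\\
\Delta\dot u_i-2\Lambda\dot J-2(\eta_j+\eta_k)&=S_{2i}\,,\label{l2}\\
\Theta^-&=S_3\,,\label{l3}\\
\Delta\eta_i+2\Delta(\dot u_j+\dot u_k)-4\Lambda\dot J-2\Lambda d\dot\omega&=S_{4i}\,,\label{l4}
\end{align}
\end{subequations}
where $\Theta=d\dot\omega-\frac12\sum_idd^c\dot u_i+\dot J$. The term $\dot J$ in $\Theta$ comes from varying the projection in (\ref{e3}), which acts on the background form $-J_0$. Given (\ref{l2}), equation (\ref{l4}) is equivalent to
\begin{equation}
(\Delta+4)\eta_i=2\Lambda\Theta+S_{4i}+S_{2i}-S_{2j}-S_{2k}\,.\label{l5}
\end{equation}

We have $(\Delta+4)y=-4y^2$. The first condition in (\ref{bc}) therefore gives $\Delta\eta_i=-4\eta_i+O(y^s)$. The other three then show that $\Theta$ and the left-hand sides of (\ref{l1}) and (\ref{l2}) are $O(y^s)$. By (\ref{l5}), so is that of (\ref{l4}). This completes the proof that $\mathcal F$ maps into (\ref{target}).

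To solve the system we need the Green kernels of four operators. The distance $\mathsf d$ between $z$ and $z'$ satisfies $\cosh^2\mathsf d=|1-z\cdot\bar z'|^2/(yy')$, and $\vol=y^{-3}d^4z$. We use Proposition 1.4.10 of \cite{rudin}, which states that for $\mu>-1$
\begin{equation}
\int_B\frac{y'^{\mu}\,d^4z'}{|1-z\cdot\bar z'|^{m}}=
\begin{cases}O(1)\,,&m<\mu+3\,,\\ O(y^{\mu+3-m})\,,&m>\mu+3\,.\end{cases}\label{fr}
\end{equation}
It follows that a locally integrable kernel decaying as $(\cosh\mathsf d)^{-2a}$, with $a>s$, maps $O(y^s)$ to $O(y^s)$.

The operators $-\Delta$ and $12-\Delta$ on functions, and $\square=dd^*+d^*d$ on 1-forms, have $L^2$ spectrum in $[1,\infty)$ \cite{pedon}. Let $\mathcal D$ be one of them, with Green kernel $\mathcal G$. We apply Agmon's argument. For a cut-off $\varphi$ vanishing near the pole,
\[
\|\varphi\mathcal G\|^2\le\langle\mathcal D(\varphi\mathcal G),\varphi\mathcal G\rangle=\big\||d\varphi|\,\mathcal G\big\|^2.
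\]
Taking for $\varphi$ truncations of $e^{m\mathsf d}$ shows that $e^{m\mathsf d}\mathcal G$ is square-integrable at infinity for every $m<1$. By homogeneity $|\mathcal G|$ depends only on $\mathsf d$, and spheres have area of order $e^{4\mathsf d}$. Local elliptic estimates then show that $\mathcal G$ and its derivatives are $O(e^{-(2+m)\mathsf d})$. Since $s<\frac32$, these three Green operators preserve $O(y^s)$ decay.

The fourth operator, $\Delta+4$, has no spectral gap, but its kernel is explicit. It is $-1/(4\pi^2\sinh^2\mathsf d)$. Let $\eta_i$ be its convolution with a source $Q_i=O(y^s)$, and write
\[
\frac1{\sinh^2\mathsf d}=\frac1{\cosh^2\mathsf d}+\frac1{\sinh^2\mathsf d\,\cosh^2\mathsf d}\,.
\]
The second term contributes $O(y^s)$. The first contributes $y$ times a multiple of
\[
I(z)=\int_B\frac{y'^{-2}Q_i(z')\,d^4z'}{|1-z\cdot\bar z'|^2}\,,
\]
which is bounded by (\ref{fr}). The $h_0$-gradient of $\log|1-z\cdot\bar z'|$ is $O(y^{1/2}|1-z\cdot\bar z'|^{-1/2})$. So (\ref{fr}) with $m=\frac52$ gives $dI=O(y^{s-1})$.

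Thus $\tilde\eta=\eta_i/y$ is bounded at infinity, and oscillates by $O(y^{s-1})$ on unit balls. It also satisfies $\Delta\tilde\eta+2\langle d\log y,d\tilde\eta\rangle=O(y^{s-1})$. Schauder estimates, applied on each ball to $\tilde\eta$ minus a constant, give the first condition in (\ref{bc}).

Near a centre, all four kernels have the usual $\mathsf d^{-2}$ singularity. Because $1<2\gamma<2$, the standard potential estimates in four dimensions give the following.
\begin{itemize}
\item A source $O(\rho^{2\gamma-4})$ is integrable. Its potential is $O(\rho^{2\gamma-2})$, and the potential of its divergence is $O(\rho^{2\gamma-3})$.
\item A source $O(\rho^{2\gamma-2})$ gives an affine function plus $O(\rho^{2\gamma})$.
\item A source that is affine up to $O(\rho^{2\gamma})$ gives a cubic polynomial plus $O(\rho^{2\gamma+2})$.
\end{itemize}
Rescaled Schauder estimates supply the corresponding bounds on derivatives, both here and at infinity.

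We now solve (\ref{lin}) in four steps, treating the sources as distributions on $B$.

\emph{Step 1.} Let $\nu_1=2\,\square^{-1}d^*S_3\in\cC^{n+1}(\rho^{2\gamma-3}y^s)$. The function $d^*\nu_1$ is harmonic on $B$ and decays, so it vanishes. Hence $d^*(d\nu_1)^-=\frac12d^*d\nu_1=d^*S_3$. The anti-self-dual form $\Xi=S_3-(d\nu_1)^-$ is therefore co-closed, and so closed. Being harmonic, it is smooth on all of $B$. It is also $O(y^s)$.

\emph{Step 2.} Use the explicit kernel to solve
\[
(\Delta+4)\eta_i=Q_i\equiv2\Lambda d\nu_1+S_{4i}+S_{2i}-S_{2j}-S_{2k}\,.
\]
Then $\eta_i$ satisfies its conditions in (\ref{spaces}) and (\ref{bc}).

\emph{Step 3.} Put $Y_i=-\frac12(\eta_j+\eta_k)+Y_i'$, where $Y_i'=\Delta^{-1}(S_{2i}+\frac12Q_j+\frac12Q_k)=O(y^s)$. Then
\[
\Delta Y_i=2(\eta_j+\eta_k)+S_{2i}\,.
\]
This equation shows that $Y_i$ is affine up to $O(\rho^{2\gamma})$ at each centre.

\emph{Step 4.} Put $K=\frac18\eta+K'$, where $K'=(\Delta-12)^{-1}\big(S_1+\sum_i(2Y_i'-\frac18Q_i)\big)=O(y^s)$. Then
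\[
(\Delta-12)K=S_1+2\textstyle\sum_iY_i\,,
\]
so $K$ is a cubic polynomial up to $O(\rho^{2\gamma+2})$ at each centre.

Now set
\begin{equation}
\dot J=dd^cK+\Xi\,,\qquad \dot u_i=Y_i+2K\,,\qquad \dot\omega=\nu_1+2d^cK+\tfrac12\textstyle\sum_id^cY_i\,.
\end{equation}
This gives $\Theta=d\nu_1+\Xi$. Substitution shows that (\ref{l1})--(\ref{l3}) and (\ref{l5}) hold, as do the conditions (\ref{bc}).

It remains to write this solution in the form (\ref{var}). On each ball $x<5x_0$, $\dot J$ has a potential $\tilde K$ that is a cubic polynomial up to $O(\rho^{2\gamma+2})$. Every real polynomial of degree at most three is the sum of a pluriharmonic polynomial and one of the form ${\rm Re}(\bar w\cdot T(w))$. We can therefore choose $T$ and a pluriharmonic $\Pi$ with $\tilde K-\Pi-\kappa_T=O(\rho^{2\gamma+2})$. Take
\[
\kappa=\textstyle\sum\chi(x/2)\,(\tilde K-\Pi-\kappa_T)\,,\qquad \alpha=\dot J-dd^c(\kappa+\kappa_T)\,.
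\]
Let $\ell_i$ be the affine part of $\dot u_i-\frac16\Delta\kappa_T$ at the centre. Equation (\ref{l1}) gives $\sum_i\ell_i=0$. The remainders $U_i$ and $\nu$ lie in the spaces (\ref{spaces}).

This proves surjectivity, and hence the existence of a solution satisfying (\ref{bound}). No balance condition on the positions has arisen.

\subsection{Global analysis}\label{global}

Equations (\ref{ma}), (\ref{e2}), (\ref{e3}) and (\ref{e4}) are elliptic for the K\"ahler potential, $u_i$, the closed form $d\omega$ and $H_i$ respectively. Using them in this order gains two derivatives on each pass. These fields are therefore smooth on $M$, and so is $\omega$ after a shift of $t$.

\paragraph{Infinity.} Conditions (\ref{bc}) give, with errors $O(\varepsilon y^s)$ in the $h_0$-norm,
\[
h=h_0-\frac\eta{2y}|dz|^2,\qquad \omega=(1+\tfrac12\eta)\omega_0\,,\qquad \beta^i=(1+\tfrac12\eta-\eta_i)\omega_0\,.
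\]
To the same accuracy,
\begin{equation}
f^{3/2}\omega=\omega_0\,,\qquad \beta^i=\omega/H_i\,.\label{cancel}
\end{equation}
Put $y=1/(1+R^2)$. After a rotation $z\to e^{it}z$, the metric $h_0-(dt+\omega_0)^2$ is static global AdS$_5$ with radial coordinate $R$. In its static orthonormal frame, $dt$ and $dz$ have components $O(R^{-1})$, and an $h_0$-unit covector has components $O(R)$. By (\ref{cancel}), $f\,ds^2$ differs from the AdS metric by $O(y^sR^2)=O(R^{-\gamma})$. Also $f$ and $X_i$ are $1+O(R^{-2})$, and $A^i$ tends to $-dt$ on the boundary. This proves (ii).

\paragraph{Causality.} The squared norm of $dt$ is $-f(H_1H_2H_3-|\omega|_h^2)$. So $t$ is a time function, and closed causal curves are excluded, if
\begin{equation}
H_i>0\,,\qquad |\omega|_h^2<H_1H_2H_3\,.\label{ctc}
\end{equation}
We have $|\omega_0|^2_{h_0}=1-y$, and the vector dual to $\omega_0$ has Euclidean length $O(y)$. Near infinity, (\ref{cancel}) then gives $f^3|\omega|^2_h=1-y+O(\varepsilon y^s)<1$. On any fixed compact subset of $M$, (\ref{ctc}) follows from (\ref{bound}).

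It remains to treat a small fixed neighbourhood of each centre. By (\ref{range}), $\frac12\delta\varepsilon\le L_i\le2\varepsilon$. Since $|\eta_i|\le C\varepsilon^\gamma(\varepsilon/x)^{1-\gamma}$, we have
\[
H_i\ge(1-C\varepsilon^\gamma)(1+L_i/x)\,,\qquad \sqrt{H_1H_2H_3}\ge(1-C\varepsilon^\gamma)\big[1+(\Gamma/x)^{3/2}\big].
\]
Equation (\ref{gam}) gives $4|\varpi|^2\le(1-\delta/8)\Gamma^3$. Moreover $h$ differs from $h_0$ by a relative error $O(\varepsilon)$, and from the base of the throat by $O(x+\varepsilon)$. If the neighbourhood is small enough, there is therefore a $\delta'>0$, independent of $\varepsilon$, such that
\[
|\omega_0|_h\le1-\delta',\qquad |\varpi/x|_h\le(1-\delta')(\Gamma/x)^{3/2}.
\]
Finally,
\[
|\nu|_h\le C\varepsilon^{\gamma-1/2}(\varepsilon/x)^{3/2-\gamma}\le C\varepsilon^{\gamma-1/2}\big[1+(\Gamma/x)^{3/2}\big].
\]
As $\gamma>\frac12$, (\ref{ctc}) holds for small $\varepsilon$. This proves (i).

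\paragraph{The horizons.} Fix the solution and one centre. In the coframe $(x\,dt,dx/x,d\theta)$, the fields differ from those of the throat by $O(x^\gamma)$, up to a gauge transformation. Pass to the Gaussian null coordinates of the throat. The coframe $(r\,dv,dr/r,d\theta)$ is related to the previous one by bounded matrices, so the differences are $O(r^\gamma)$ in it too. These estimates, and those below, persist under $r\del_r$ and $\del_\theta$ to the orders we need. The coframe has bounded structure functions, so the scalar invariants tend to their throat values.

The component $g_{rr}$ may still be of order $r^{\gamma-2}$, so the coordinates must be corrected. Consider null geodesics with momentum $dv+p_r\,dr+r^{-1}\pi\cdot d\theta$. By (\ref{gnc}), the null condition can be solved for small $r$ and $\pi$ as
\[
r^2p_r=-\mathcal H(r,\theta,\pi)\,,\qquad \mathcal H=\mathcal H_0(\theta,\pi)+O(r^\gamma)\,,
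\]
where $\mathcal H_0$ vanishes to second order at $\pi=0$. With $r$ as the evolution parameter, Hamilton's equations are
\begin{equation}
r\frac{d\theta}{dr}=\del_\pi\mathcal H\,,\qquad r\frac{d\pi}{dr}=\pi-\del_\theta\mathcal H\,.
\end{equation}
Send these geodesics inwards from the surface $v=0$, $r=r_0$, with $\pi=0$. Then
\[
\pi(r)=r\int_r^{r_0}\del_\theta\mathcal H\,\frac{dr'}{r'^2}\,,\qquad \del_\theta\mathcal H=O(|\pi|^2+r^\gamma)\,.
\]
Since $\gamma<1$, a continuity argument gives $\pi=O(r^\gamma)$ when $r_0$ is small. Hence $\theta=\theta'+O(r^\gamma)$ for some limit $\theta'$. The same argument applies to the equations differentiated with respect to the initial point, because $\del_\theta^2\mathcal H$ and $\del_\theta\del_\pi\mathcal H$ are $O(r^\gamma)$ along the geodesics. It shows that the map from the initial point to $\theta(r)$ is within $O(r_0^\gamma)$ of the identity in $C^1$. There are thus no caustics.

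The geodesics therefore sweep out a null graph $v=V(r,\theta)$, with $r\,dV=O(r^\gamma)$ in our coframe. Their affine parameter, measured from $r=0$, is $r'=r(1+O(r^\gamma))$. In the coordinates $(v-V,r',\theta')$ the metric has exactly the form (\ref{gnc}). Dropping the primes, $\mathsf F$, $\mathsf k$, $\mathsf g$ and $X_i$ equal their throat values up to $O(r^\gamma)$. The $O(r^{\gamma-1})$ radial component of $A^i$ can be gauged away, and then the same is true of $A^i_v/r$ and $A^i_\theta$. So $r=0$ is a degenerate Killing horizon with the required near-horizon geometry. First derivatives of the fields are $O(r^{\gamma-1})$, which is square-integrable.

\paragraph{Extension through the horizons.} We attach, as the region $r<0$, the analytic extension of (\ref{klr}) in Gaussian null coordinates. We take the same $(q_i,b)$, with $\lambda$ still to be chosen. After a residual gauge transformation, the combined fields are of class $C^{0,\gamma}$ with square-integrable derivatives. The field equations then make sense as distributions \cite{gt}. When written in divergence form, they hold across $r=0$ if their fluxes through surfaces of constant $r$ are continuous.

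For a metric (\ref{gnc}), the inverse components $g^{rr}$ and $g^{r\theta}$ vanish at $r=0$, and no field depends on $v$. The scalar and Maxwell fluxes therefore involve radial derivatives only through $r\del_r$, and are continuous. The same holds for the flux $\Gamma^r_{\mu\nu}-\delta^r_{(\mu}\del_{\nu)}\log\sqrt{-g}$ of the Ricci tensor, with one exception. Its $rr$ component is minus the expansion
\[
\vartheta=\del_r\log\sqrt{\det\mathsf g}\,.
\]
On the exterior side, the Raychaudhuri equation expresses $\del_r\vartheta$ as a quadratic form in first derivatives. Hence $\del_r\vartheta=O(r^{2\gamma-2})$ is integrable, and $\vartheta$ has a limit $\vartheta_+(\theta)$. We must match it with the interior limit $\vartheta_-$.

The interior coordinates depend on a choice of cross-section of the horizon. Changing it adds $\nabla^2\varphi-\mathsf k\cdot\nabla\varphi$ to $\vartheta_-$, where $\varphi$ is an arbitrary function on $S^3$ \cite{ll}. This operator has index zero, and by the maximum principle its kernel consists of the constants. Since $d\Gamma+\Gamma\mathsf k$ is divergence-free, its range is the orthogonal complement of $\Gamma$. So it suffices to match $\int\Gamma\vartheta_\pm$. The first variation of the area in (\ref{area}), with $\del r/\del x=\Gamma/(2\sqrt D)$, gives
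\begin{equation}
\int_{S^3}\Gamma\,\vartheta_-=\frac{2\pi^2D_1}{c^2-b^2}\,\lambda\,.
\end{equation}
As $D_1>0$, a suitable real $\lambda$ achieves the matching. This proves (iii).

The Killing vector $\del_t$ is timelike throughout the exterior, so every exterior point can signal to infinity. Future-directed curves cross each surface $r=0$ only inwards. These surfaces are thus the $N$ components of the event horizon, with total area $\sum2\pi^2\sqrt D/(c^2-b^2)$. Seen from the static frame, the black holes orbit rigidly with unit angular velocity in both planes.

\section{Black Holes with Charged Scalar Hair}

We now keep three further complex scalars $\zeta_i=\tanh(\tau_i/2)\,e^{i\varsigma_i}$ of the $SO(6)$ theory. The term $4\sum_iX_i^{-1}$ in (\ref{lag}) is replaced by
\[
4\sum_{i<j}X_iX_j\cosh\tau_i\cosh\tau_j-\sum_i\Big[2X_i^2\sinh^2\tau_i+\tfrac12(\del\tau_i)^2+\tfrac12\sinh^2\tau_i\,(\del\varsigma_i-2A^i)^2\Big].
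\]
In the gauge $\varsigma_i=0$ this is the truncation of \cite{llpv}. Our result for it is the following.

\medskip
{\it Fix the points, $\gamma$ and $\delta$ as before. Let $\Upsilon_1,\Upsilon_2,\Upsilon_3$ be any bounded holomorphic functions on $B$ that vanish to at least second order at every centre. For sufficiently small $\varepsilon$, parameters obeying (\ref{range}), and $0\le a\le\varepsilon$, there is a supersymmetric solution with properties (i)--(iii) and
\begin{equation}
\zeta_i=\sqrt a\,(\Upsilon_i\circ\Phi)\,e^{-2u_i}.\label{hair}
\end{equation}
The $\zeta_i$ vanish on the horizons, and have the source-free fall-off $O(R^{-2})$.}
\medskip

This includes the case of a single black hole. The idea of using modes that vanish at the centre comes from the probe analysis in \cite{choi}.

\subsection{The BPS solution}

The supersymmetry conditions and Maxwell equations are (3.16), (3.17), (3.20), (3.22) and (3.32) of \cite{llpv}. The other field equations follow from them \cite{bo}. Their equation (3.22) says that $\beta^i=-\frac12d^c\log|\zeta_i|$ in the gauge $\varsigma_i=0$, and it is solved by (\ref{hair}). Their (3.20) then reads $\cR=\frac12\sum_idd^c\log\sinh\tau_i$, which follows from
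\begin{equation}
\log(J^2/\hat J^2)-2\textstyle\sum_iU_i-\sum_i\log(1-|\zeta_i|^2)=0\,.
\end{equation}
Equation (\ref{e3}) is unchanged, while (\ref{e2}) and (\ref{e4}) become
\begin{align}
\Lambda d\beta^i&=2(H_j\cosh\tau_k+H_k\cosh\tau_j)\,,\nonumber\\
\Delta H_i+d\beta^j\wedge d\beta^k/\vol&=2\cosh\tau_i\,\Lambda d\omega-4H_jH_k\sinh^2\tau_i\,.
\end{align}
The gauge $\varsigma_i=0$ fails at the zeros of $\Upsilon_i$. However, the fields (\ref{fields}) and (\ref{hair}) are regular there, so the equations hold by continuity.

We use the ansatz (\ref{ansatz}) again, with $a$ as an additional parameter. Every new term is a smooth function of the $|\zeta_i|^2$ that vanishes at zero, multiplied by a quantity with the scaling weight of the equation it appears in. Near a centre, the double zero gives $|\zeta_i|^2=O(a\,x^{2-C\varepsilon})$. Derivatives with respect to the parameters only add logarithms, so all of these are $O(x^\gamma)$. Near infinity $|\zeta_i|^2=O(a\,y^2)$. The same bound holds for its derivatives, because a bounded holomorphic function has bounded $h_0$-derivatives by the Cauchy estimates.

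Thus $\mathcal F$ is still a smooth map into (\ref{target}). At $a=0$ it is the map of section \ref{multi}, so its derivative with respect to $\mathcal U$ is still onto. We again obtain a solution satisfying (\ref{bound}).

\subsection{Global analysis}

The proofs of (i) and (ii), and the construction of Gaussian null coordinates, used only ellipticity, (\ref{ansatz}) and (\ref{bound}). They apply without change.

The gauge transformation that makes $A^i$ regular at a horizon multiplies $\zeta_i$ by a $v$-independent phase with bounded $r\del_r$ and $\del_\theta$ derivatives. Hence $\zeta_i=O(r^\gamma)$ and $\del_r\zeta_i=O(r^{\gamma-1})$. The scalars then contribute $O(r^{2\gamma-2})$ to the Raychaudhuri equation, and their own flux tends to zero at $r=0$. The matching argument therefore goes through with $\zeta_i=0$ for $r<0$, which proves (iii).

\section{Conclusion}

We have shown that the supersymmetric black holes with independent rotation parameters of \cite{cclp,klr} belong, at small charge, to a much larger family. It allows any number of horizons, each with its own four parameters and an arbitrary position. It also allows charged scalar hair labelled by three holomorphic functions. The exteriors are smooth, free of closed timelike curves, and asymptotic to global AdS$_5$. It follows that the KLR family is not unique once horizons of the regularity described in (iii) are admitted. There is no conflict with the theorems of \cite{unique}, which assume more symmetry and smoothness.

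Several questions remain open. We have not determined the optimal differentiability at the horizons, where tidal forces may diverge. The fall-off proved in (ii) fixes the boundary data, but we have not extracted the higher-order terms needed to evaluate the total mass and angular momenta. It would also be of interest to continue the solutions to large charges, and away from extremality.

\end{document}
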